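\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Test}{{\rm Test}}
\newcommand{\Sloc}{{\rm S}^p_{loc}}
\newcommand{\bdiv}{\mathbf{div}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capp}{cap}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Riesz measures and the Wiener criterion\\ for upper gradient minimizers}
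\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on a complete and separable metric measure space, a function is a $p$-superminimizer if and only if its multivalued $p$-Laplacian contains a non-positive measure. This frees the characterization of Gigli and Mondino from doubling, Poincar\'e inequality and infinitesimal strict convexity. In this generality the class of test functions matters: we construct a compact space on which Lipschitz functions are not dense in $W^{1,p}$. On doubling spaces with a Poincar\'e inequality we extend the characterization to all $p$-superharmonic functions. We deduce two-sided Wolff potential estimates, the Cartan property and the necessity of the Wiener criterion for the potential theory based on upper gradients.
\end{abstract}

\tableofcontents

\section{Introduction}

A function $g$ on an open set $\Omega\subset\R^d$ is a $p$-superminimizer if its $p$-energy cannot be decreased by adding a non-negative, compactly supported function. This happens exactly when
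\begin{equation}\label{eq:eucl}
-{\rm div}(|\nabla g|^{p-2}\nabla g)=\mu\qquad\text{for some measure }\mu\geq0 .
\end{equation}
The finest results of the Euclidean theory depend on the second description. Kilpel\"ainen and Mal\'y \cite{KiMa} estimated $g$ pointwise by the Wolff potential of $\mu$, and in this way proved that the Wiener condition is necessary for boundary regularity.

On a metric measure space $(X,\sfd,\mm)$ the variational description still makes sense, with the minimal weak upper gradient $|Dg|$ in place of $|\nabla g|$. The resulting theory is presented in \cite{BB}. For lack of an equation, the necessity of the Wiener condition has remained open in it, even on doubling spaces with a Poincar\'e inequality; see \cite{BBL2,BH} and, for the recent state of the question, \cite{BBM}. Wolff estimates and the full Wiener criterion are known for Cheeger $p$-harmonic functions \cite{BMS,JB06,Hara}, but these minimize a different energy.

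\bigskip

Gigli and Mondino \cite{GM} used the calculus of \cite{G15} to give a meaning to \eqref{eq:eucl}. Their $p$-Laplacian $\bdiv(|Dg|^{p-2}\nabla g)$ is a set of measures, which can have more than one element. On doubling spaces with a Poincar\'e inequality they proved that $g$ is a $p$-minimizer if and only if this set contains $0$ \cite[Theorem 4.2]{GM}. For superminimizers they obtained a measure only on infinitesimally strictly convex spaces, where the $p$-Laplacian is single valued \cite[Corollary 4.4]{GM}.

Duality for upper gradient energies has been developed further since then. G\'orny and Maz\'on \cite{GoMa} described the subdifferential of the energy by vector fields. Ambrosio, Ikonen, Lu\v ci\'c and Pasqualetto \cite{AILP} defined $p$-Laplacian measures on general spaces, identified them with divergences of gradients, and constructed one for a minimizer of the condenser capacity when $\mm$ is finite. Eriksson-Bique and Sarsa \cite{EBS} represented $p$-harmonic functions by measures on gradient curves, and showed that the sheaf property fails in the $\ell^1$ plane. To our knowledge none of these works gives a signed $p$-Laplacian for a general superminimizer.

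\bigskip

Our main result, Theorem \ref{thm:main}, does so with no geometric assumption on the space. For open sets $U\subset\Omega$ it states that
\[
\begin{array}{c}
g\text{ is a $p$-superminimizer on }\Omega\\
\text{and a $p$-subminimizer on }U
\end{array}
\quad\Longleftrightarrow\quad
\begin{array}{c}
-\mu\in\bdiv(|Dg|^{p-2}\nabla g)\text{ on $\Omega$}\\
\text{for some }\mu\geq0\text{ with }\mu(U)=0 .
\end{array}
\]
The choice $U=\Omega$ gives the characterization of minimizers, and $U=\emptyset$ gives that of superminimizers. The measure is not unique, and not every element of the $p$-Laplacian has the right sign. The point is to \emph{select} a good one. The first variation of the energy is sublinear and non-negative on the cone of admissible perturbations, so the Hahn--Banach theorem provides a vector field which is non-negative on the same cone. Suitable cones also yield a Riesz measure for every unbounded $p$-superharmonic function (Theorem \ref{thm:superharm}) and a capacitary measure for an arbitrary set.

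The main theorem holds both for Lipschitz and for Sobolev perturbations, with corresponding test functions in the equation. In \cite{GM} the two versions are equivalent. Theorem \ref{thm:example} shows that in general they are not. The same example gives a negative answer to the question, recorded in \cite{EBPC}, whether Lipschitz functions are always norm dense in $W^{1,p}$.

Section \ref{se:appl} contains three applications, all on doubling spaces with a Poincar\'e inequality.
\begin{itemize}
\item[1)] Every non-negative $p$-superharmonic function satisfies two-sided Wolff potential estimates with respect to each of its Riesz measures (Theorem \ref{thm:wolff}). The iteration is that of \cite{KiMa}, which needs neither uniqueness nor monotonicity.
\item[2)] A boundary point is regular for upper gradient $p$-harmonic functions if and only if the Wiener integral diverges (Theorem \ref{thm:wiener}), and the Cartan property holds (Corollary \ref{cor:cartan}). Previously known were sufficiency \cite{BMS,JB08}, a weaker necessary condition \cite{JB09} and a weak Cartan property \cite{BBL1}.
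\item[3)] A finite dimensional normed space has the sheaf property if and only if its norm is strictly convex (Proposition \ref{prop:sheaf}). This extends the counterexample of \cite{EBS} to all norms which are not strictly convex. We do not characterize the sheaf property among general metric measure spaces.
\end{itemize}

\section{Preliminaries}

\subsection{Metric measure spaces and Sobolev classes}

We fix conjugate exponents $p,q\in(1,\infty)$ and always assume that
\begin{equation}\label{eq:mms}
(X,\sfd)\text{ is complete and separable, and $\mm$ is a Borel measure, positive and finite on balls.}
\end{equation}
The letter $\Omega$ denotes an open set. We write $A\Subset\Omega$ if $A$ is bounded and $\sfd(A,X\setminus\Omega)>0$. A Radon measure on $\Omega$ is a Borel measure which is finite on Borel sets $A\Subset\Omega$.

We denote by $W^{1,p}(X)$ the Newtonian space \cite{BB}, which agrees with the space used in \cite{GM} by \cite{AGS}, and by $|Df|$ the minimal $p$-weak upper gradient. Pointwise statements refer to Newtonian representatives. These are unique quasi-everywhere (q.e.), that is, outside a set of zero Sobolev capacity. We use the following standard facts.

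The map $f\mapsto|Df|$ is a.e.\ a seminorm and obeys the Leibniz inequality. It is local: $|Df|=|Dh|$ a.e.\ on $\{f=h\}$, and $|Df|=0$ a.e.\ on $f^{-1}(N)$ if $N\subset\R$ is negligible. For Lipschitz $\varphi$ we have $|D\varphi(f)|=|\varphi'(f)||Df|$. For Lipschitz $f$, the function $|Df|$ is bounded by the local Lipschitz constant. Finally, if $f_n\to f$ in $L^p$ and $|Df_n|\leq G_n\to G$ in $L^p$, then $f$ has a representative in $W^{1,p}(X)$ and $|Df|\leq G$.

Let $W_c(\Omega)$ be the space of bounded $f\in W^{1,p}(X)$ with $\supp f\Subset\Omega$. Its continuous elements form $\Test_p(\Omega)$ and its Lipschitz elements form $\Test(\Omega)$.

\begin{lemma}[Approximation]\label{le:approx}
Every non-negative $f\in W_c(\Omega)$ is the $W^{1,p}$-limit of non-negative functions $f_n\in\Test_p(\Omega)$ supported in a fixed set $A\Subset\Omega$. If Lipschitz functions are dense in $W^{1,p}(X)$, one can take $f_n\in\Test(\Omega)$.
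\end{lemma}
\begin{proof}
Under \eqref{eq:mms}, continuous functions are dense in $W^{1,p}(X)$ by \cite{EBPC}. Take continuous (respectively Lipschitz) $h_n\to f$ in $W^{1,p}$ and a.e., and let $M>\sup f$. Then
\[
|D(\min\{h_n^+,M\}-f)|\leq|D(h_n-f)|+\one_{\{h_n\notin(0,M)\}}|Df|.
\]
This tends to $0$ in $L^p$, because $|Df|=0$ a.e.\ on $\{f=0\}$. Now multiply by a non-negative $\chi\in\Test(\Omega)$ equal to $1$ on $\supp f$.
\end{proof}

Let $V(\Omega)$ be the algebra of bounded functions $f$ on $\Omega$ such that $\chi f\in W^{1,p}(X)$ for all $\chi\in\Test(\Omega)$. Let ${\rm T}^p(\Omega)$ be the class of a.e.\ finite functions $g$ whose truncations $g^k:=\max\{-k,\min\{g,k\}\}$ all belong to $V(\Omega)$. By locality $|Dg|$ is well defined, with $|Dg^k|=\one_{\{|g|<k\}}|Dg|$. If $g\in{\rm T}^p(\Omega)$ and $f\in V(\Omega)$, then $g+f\in{\rm T}^p(\Omega)$. We write $g\in\Sloc(\Omega)$ if $g\in{\rm T}^p(\Omega)$ and $|Dg|\in L^p(A)$ for all Borel $A\Subset\Omega$.

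\subsection{The first variation of the energy}

For $g\in{\rm T}^p(\Omega)$ and $f\in V(\Omega)$ set
\[
P_g(f):=\lim_{\eps\downarrow0}\frac{|D(g+\eps f)|^p-|Dg|^p}{p\eps}.
\]
By convexity the quotient decreases a.e.\ as $\eps$ decreases. In the notation of \cite{G15,GM},
\[
P_g(f)=D^+f(\nabla g)|Dg|^{p-2},\qquad -P_g(-f)=D^-f(\nabla g)|Dg|^{p-2}.
\]
The properties of $|D\cdot|$ imply that $P_g(f)$ is local in both $f$ and $g$, that it is a.e.\ sublinear in $f$, and that
\begin{equation}\label{eq:P}
|P_g(f)|\leq|Dg|^{p-1}|Df|,\qquad P_g(\pm g^k)=\pm|Dg^k|^p\qquad\text{a.e.}
\end{equation}

\begin{definition}[Sub/superminimizers]
A function $g\in\Sloc(\Omega)$ is a $p$-superminimizer on $\Omega$ if
\begin{equation}\label{eq:min}
\int_{\supp f}|Dg|^p\,\d\mm\leq\int_{\supp f}|D(g+f)|^p\,\d\mm
\end{equation}
for all non-negative $f\in W_c(\Omega)$. It is a $p$-subminimizer if $-g$ is a $p$-superminimizer, and a $p$-minimizer if it is both. We add the words `for Lipschitz perturbations' when \eqref{eq:min} is only required for $f\in\Test(\Omega)$.
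\end{definition}

By truncation, allowing unbounded $f$ would give the same notion. By monotonicity of the quotients and dominated convergence, for $g\in\Sloc(\Omega)$ and $f\in W_c(\Omega)$ we have
\begin{equation}\label{eq:var}
\eqref{eq:min}\text{ holds for }\eps f\text{ for every }\eps>0\qquad\Longleftrightarrow\qquad\int P_g(f)\,\d\mm\geq0 .
\end{equation}

\subsection{Potential theory on PI spaces}\label{se:PI}

We call $X$ a PI space if, in addition to \eqref{eq:mms}, $\mm$ is doubling and a weak $(1,p)$-Poincar\'e inequality holds. Such a space is proper, and Lipschitz functions are dense in $W^{1,p}(X)$. On PI spaces all constants depend only on $p$ and on the doubling and Poincar\'e constants. We will use the following published results.

\begin{itemize}
\item[(P1)] \emph{Sobolev inequality} \cite[Chapters 4 and 5]{BB}. There is $\kappa>1$ such that, if $f\in W^{1,p}(X)$ vanishes outside $B=B_r(x)$, then
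\[
\Big(\fint_B|f|^{\kappa p}\,\d\mm\Big)^{1/\kappa}\leq C\fint_B\big(r^p|Df|^p+|f|^p\big)\,\d\mm .
\]
The term $|f|^p$ can be omitted if $r<\frac13\diam X$.

\item[(P2)] \emph{Superharmonic functions} \cite{KM02,AB}, \cite[Chapter 9]{BB}. Call $u$ lsc-regularized if $u(x)=\operatorname{ess\,lim\,inf}_{y\to x}u(y)$ at every point. A function $u:\Omega\to(-\infty,+\infty]$ is $p$-superharmonic if and only if it is a.e.\ finite and lsc-regularized, and $\min\{u,k\}$ is a $p$-superminimizer for every $k$. The reader may take this as the definition. A $p$-harmonic function is a continuous $p$-minimizer, and every lsc-regularized $p$-minimizer is continuous.

\item[(P3)] \emph{Weak Harnack inequality} \cite{KM03}, \cite[Chapters 8 and 9]{BB}. There are $s>p-1$ and $\Lambda\geq4$ such that every non-negative $p$-superharmonic function on $B_{\Lambda r}(x)$ satisfies
\[
\Big(\fint_{B_r(x)}u^s\,\d\mm\Big)^{1/s}\leq C\inf_{B_r(x)}u .
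\]

\item[(P4)] \emph{Capacitary potentials} \cite[Chapters 6--8]{BB}. For $A\subset B_r(x)$, let $\capp(A,B_{2r}(x))$ be the infimum of $\int|D\phi|^p\,\d\mm$ over all $\phi\in W^{1,p}(X)$ which vanish outside $B_{2r}(x)$ and satisfy $\phi\geq1$ q.e.\ on $A$. If $r<\frac16\diam X$, there is a minimizer $u$ with $0\leq u\leq1$ which is $p$-superharmonic on $B_{2r}(x)$. It is called the potential of $A$ in $B_{2r}(x)$.

\item[(P5)] \emph{Dirichlet problem} \cite{BB06}, \cite[Chapters 8 and 11]{BB}. Let $\Omega$ be bounded, with complement of positive capacity. For $f\in W^{1,p}(X)$ there is a unique $p$-harmonic function $H_\Omega f$ on $\Omega$ whose extension by $f$ belongs to $W^{1,p}(X)$. If $f_1\leq f_2$ q.e.\ outside $\Omega$, then $H_\Omega f_1\leq H_\Omega f_2$. A point $x\in\partial\Omega$ is regular if $H_\Omega f(y)\to f(x)$ as $\Omega\ni y\to x$, for every $f\in\Test(X)$; Perron solutions with continuous data give the same notion. If $x$ is regular for $\Omega$, then it is regular for $\Omega\cap B_r(x)$ for every $r>0$.
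\end{itemize}

We fix once and for all $\tau\in(1,p)$ so close to $1$ that
\begin{equation}\label{eq:gamma}
\gamma:=\tau(p-1)\leq\min\{s,\kappa(p-\tau)\}.
\end{equation}
Note that $0<p-\tau<\gamma$. A \emph{cut-off for $B_\rho(x)$} is a $4/\rho$-Lipschitz function $\eta\in\Test(B_\rho(x))$ with $0\leq\eta\leq1$ and $\eta=1$ on $B_{\rho/2}(x)$.

\section{The fluxes of a function}

\subsection{Definition and calculus rules}

The following object stands for the vector field $|\nabla g|^{p-2}\nabla g$. Up to the choice of its domain, it is a gradient in the sense of \cite{G18,AILP}. We need no result from the theory of normed modules.

\begin{definition}[Flux]
A flux of $g\in{\rm T}^p(\Omega)$ is a linear map $b$ from $V(\Omega)$ to the a.e.\ defined measurable functions on $\Omega$ such that, for all $f\in V(\Omega)$ and $k>0$,
\[
|b(f)|\leq|Dg|^{p-1}|Df|,\qquad b(g^k)=|Dg^k|^p\qquad\text{a.e.}
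\]
\end{definition}

\begin{proposition}[Calculus rules]\label{prop:calc}
A linear map $b$ is a flux of $g$ if and only if $b(f)\leq P_g(f)$ a.e.\ for every $f\in V(\Omega)$. In this case, for $f,h\in V(\Omega)$ and $\varphi$ locally Lipschitz,
\[
b(\varphi(f))=\varphi'(f)\,b(f),\qquad b(fh)=f\,b(h)+h\,b(f).
\]
\end{proposition}
\begin{proof}
If $b\leq P_g$, then $-P_g(-f)\leq b(f)\leq P_g(f)$, and $b$ is a flux by \eqref{eq:P}. Conversely, if $b$ is a flux, then a.e.\ on $\{|g|<k\}$
\[
|Dg|^p+\eps b(f)=b(g^k+\eps f)\leq|Dg|^{p-1}|D(g+\eps f)|\leq\tfrac1q|Dg|^p+\tfrac1p|D(g+\eps f)|^p .
\]
Hence $b(f)\leq P_g(f)$. For the chain rule, note that a.e.\ and for all rational $c$
\[
|b(\varphi(f))-c\,b(f)|\leq|Dg|^{p-1}|\varphi'(f)-c|\,|Df| ,
\]
and let $c$ tend to $\varphi'(f(x))$. The Leibniz rule follows by polarization from the case $\varphi(t)=t^2$.
\end{proof}

\subsection{Selection and representation}

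Hahn--Banach is used in \cite[Proposition 3.14]{GM} under a hypothesis on $D^-f(\nabla g)$, which forces \emph{all} the linear minorants of $\int P_g\,\d\mm$ to have a sign. Minimality only gives information on $D^+f(\nabla g)$. The classical sandwich form of the Hahn--Banach theorem shows that this is enough to find \emph{one} minorant with a sign.

Call a Borel set $A\Subset\Omega$ \emph{admissible} for $g$ if $\int_A|Dg|^p\,\d\mm<\infty$. Admissible sets form a ring, and countably many of them cover almost all of $\Omega$.

\begin{theorem}[Selection of a flux]\label{thm:select}
Let $(X,\sfd,\mm)$ be as in \eqref{eq:mms}, $g\in{\rm T}^p(\Omega)$, and let $\mathcal C\subset W_c(\Omega)$ be a convex cone containing $0$. Assume that each $f\in\mathcal C$ vanishes a.e.\ outside some admissible set and satisfies $\int P_g(f)\,\d\mm\geq0$.

Then there is a flux $b$ of $g$ such that $\int b(f)\,\d\mm\geq0$ for every $f\in\mathcal C$.
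\end{theorem}
\begin{proof}
Let $Y$ be the vector space of simple maps $F=\sum_i\one_{A_i}f_i$ from $\Omega$ to $V(\Omega)$, where the $A_i$ are finitely many disjoint admissible sets and $f_i\in V(\Omega)$. The formula
\[
T(F):=\sum_i\int_{A_i}P_g(f_i)\,\d\mm
\]
defines a finite sublinear functional on $Y$. Let $\mathcal K$ be the set of those $F$ for which the real function $x\mapsto\sum_i\one_{A_i}(x)f_i(x)$ agrees a.e.\ with some $f\in\mathcal C$. This is a convex cone. For such $F$, locality gives $T(F)=\int P_g(f)\,\d\mm\geq0$. Put
\[
T'(F):=\inf_{G\in\mathcal K}T(F+G).
\]
Since $T(F+G)\geq T(G)-T(-F)\geq-T(-F)$, the functional $T'$ is finite, and it is sublinear. By Hahn--Banach there is a linear $L\leq T'$. Then $L\leq T$. Moreover $L\geq0$ on $\mathcal K$, because $L(-G)\leq T'(-G)\leq T(0)=0$ for $G\in\mathcal K$.

Fix $f\in V(\Omega)$. The set function $A\mapsto L(\one_Af)$ is finitely additive on admissible sets, and
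\[
|L(\one_Af)|\leq\int_A|Dg|^{p-1}|Df|\,\d\mm<\infty .
\]
It is therefore countably additive on the subsets of each admissible set. By the Radon--Nikod\'ym theorem there is a unique $b(f)$ with $L(\one_Af)=\int_Ab(f)\,\d\mm$ for all admissible $A$. The map $b$ is linear and $b(f)\leq P_g(f)$, so it is a flux. Finally, if $f\in\mathcal C$ vanishes a.e.\ outside the admissible set $A$, then $\one_Af\in\mathcal K$ and $\int b(f)\,\d\mm=L(\one_Af)\geq0$.
\end{proof}

Without local compactness a positive functional need not be a measure. Here it is one, by the argument commonly used to prove tightness of capacities.

\begin{proposition}[Representation by a measure]\label{prop:repr}
Let $\mathcal A$ be $\Test(\Omega)$ or $\Test_p(\Omega)$, and let $b$ be a flux of $g\in\Sloc(\Omega)$. Assume that $I(f):=\int b(f)\,\d\mm\geq0$ for every non-negative $f\in\mathcal A$.

Then there is a Radon measure $\mu\geq0$ on $\Omega$ such that $I(f)=\int f\,\d\mu$ for all $f\in\mathcal A$.
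\end{proposition}
\begin{proof}
The class $\mathcal A$ is a vector lattice, it is stable under $f\mapsto\min\{f,1\}$, and it generates the Borel sets of $\Omega$. By the Daniell--Stone theorem it suffices to show that $I(f_n)\to0$ whenever $f_n\in\mathcal A$ and $f_n\downarrow0$ pointwise.

Fix $\eps>0$, a dense sequence $(x_i)$ in $X$, and $\chi\in\Test(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ on $\supp f_1$. Put
\[
\eta_{k,N}:=\min\big\{1,\big(k\,\sfd(\cdot,\{x_1,\dots,x_N\})-1\big)^+\big\}.
\]
For fixed $k$ these functions are $k$-Lipschitz, and the sets $\{\eta_{k,N}\neq0\}$ decrease to $\emptyset$ as $N\to\infty$. By locality and dominated convergence, $I(\chi\eta_{k,N})\to0$. Choose $\eta_k=\eta_{k,N_k}$ with $I(\chi\eta_k)\leq2^{-k}\eps$.

We claim that $\{f_n\geq\eps\}\subset\bigcup_{k\leq n}\{\eta_k=1\}$ for some $n$. Otherwise there are points $y_n$ with $f_n(y_n)\geq\eps$ and $\sfd(y_n,\{x_1,\dots,x_{N_k}\})<2/k$ for all $k\leq n$. The sequence $(y_n)$ is totally bounded, so it has a cluster point $y$. By continuity and monotonicity $f_j(y)\geq\eps$ for all $j$, a contradiction.

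For this $n$ we have $f_n\leq\eps\chi+(\sup f_1)\sum_{k\leq n}\chi\eta_k$. Hence $I(f_n)\leq\eps(I(\chi)+\sup f_1)$, which concludes the proof.
\end{proof}

\section{Superminimizers and superharmonic functions}

\subsection{The main theorem}

\begin{theorem}[PDE characterization of $p$-superminimizers]\label{thm:main}
Let $(X,\sfd,\mm)$ be as in \eqref{eq:mms}, let $U\subset\Omega$ be open sets, with $U$ possibly empty, and let $g\in\Sloc(\Omega)$. Put $\mathcal A:=\Test_p(\Omega)$.

Then the following are equivalent:
\begin{itemize}
\item[i)] $g$ is a $p$-superminimizer on $\Omega$ and a $p$-subminimizer on $U$.
\item[ii)] There is a Radon measure $\mu\geq0$ on $\Omega$, with $\mu(U)=0$, such that for all $f\in\mathcal A$
\begin{equation}\label{eq:div}
\int D^-f(\nabla g)|Dg|^{p-2}\,\d\mm\leq\int f\,\d\mu\leq\int D^+f(\nabla g)|Dg|^{p-2}\,\d\mm .
\end{equation}
\item[iii)] There are a flux $b$ of $g$ and a Radon measure $\mu\geq0$ on $\Omega$, with $\mu(U)=0$, such that $\int b(f)\,\d\mm=\int f\,\d\mu$ for all $f\in\mathcal A$.
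\end{itemize}
The same equivalences hold with $\mathcal A:=\Test(\Omega)$ if (i) is understood for Lipschitz perturbations.
\end{theorem}
\begin{proof}$\ $\\
\noindent$\mathbf{(i)\Rightarrow(iii)}$. The set $\mathcal C:=\{f\in\mathcal A:\supp f^-\Subset U\}$ is a convex cone, because $(f_1+f_2)^-\leq f_1^-+f_2^-$. It contains all non-negative elements of $\mathcal A$. By locality,
\[
P_g(f)=P_g(f^+)+P_g(-f^-)\qquad\text{a.e.}
\]
For $f\in\mathcal C$, both terms on the right have non-negative integral by (i) and \eqref{eq:var}. Theorem \ref{thm:select} gives a flux $b$ with $\int b(f)\,\d\mm\geq0$ on $\mathcal C$, and Proposition \ref{prop:repr} gives $\mu$. If $f\in\Test(U)$, then both $f$ and $-f$ belong to $\mathcal C$, so $\int f\,\d\mu=0$. Thus $\mu(U)=0$.

\noindent$\mathbf{(iii)\Rightarrow(ii)}$. By Proposition \ref{prop:calc} we have $-P_g(-f)\leq b(f)\leq P_g(f)$.

\noindent$\mathbf{(ii)\Rightarrow(i)}$. If $f\in\mathcal A$ is non-negative, or is supported in $U$, then $\int P_g(f)\,\d\mm\geq\int f\,\d\mu\geq0$. By \eqref{eq:var}, this settles the Lipschitz version. For the other version, sublinearity and \eqref{eq:P} give
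\[
|P_g(f)-P_g(h)|\leq|Dg|^{p-1}|D(f-h)|.
\]
By Lemma \ref{le:approx}, the inequality $\int P_g(f)\,\d\mm\geq0$ thus extends to non-negative $f\in W_c(\Omega)$ and to non-positive $f\in W_c(U)$.
\end{proof}

For $\mathcal A=\Test(\Omega)$, condition \eqref{eq:div} is the definition of $-\mu\in\bdiv(|Dg|^{p-2}\nabla g)$ given in \cite{GM}. For this class of test functions, the equivalence of (ii) and (iii) is essentially contained in \cite{AILP}. The new implication is the one starting from (i). Replacing $g$ by $-g$ gives the corresponding statement for subminimizers.

\begin{remark}[The measure has to be selected]\label{re:nonunique}{\rm
Consider $\R^n$ with Lebesgue measure and a norm whose unit sphere contains a segment $[v_0-v,v_0+v]$, $v\neq0$. Here $|Df|$ is the dual norm of $\d f$. Let $\xi$ be a unit covector with $\xi(v_0)=1$, so that $\xi(v)=0$, and let $\ell$ be a covector with $\ell(v)=1$. For every smooth $\theta:\R\to[-1,1]$, the map $f\mapsto\d f(v_0+\theta(\ell)v)$ is a flux of $g=\xi$, with divergence $\theta'(\ell)$.

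Taking $\theta=0$ shows that $g$ is a $p$-minimizer. Taking $\theta=\pm\tanh$ shows that its $p$-Laplacian also contains non-zero measures of either sign. So `there is' cannot be replaced by `for every' in Theorem \ref{thm:main}, and $\mu(U)=0$ does not follow from $\mu\geq0$.
}\fr\end{remark}

\subsection{The role of the test functions}

By Lemma \ref{le:approx}, the two versions of Theorem \ref{thm:main} agree whenever Lipschitz functions are dense in $W^{1,p}(X)$. We now show that they differ in general. An infinite product was used in \cite{ACD} to produce a non-reflexive Sobolev space; ours is a product of weighted circles.

\begin{theorem}[Lipschitz perturbations are not enough]\label{thm:example}
There are a compact space $(X,\sfd,\mm)$ as in \eqref{eq:mms}, with $\mm(X)=1$, and $g\in W^{1,p}(X)$ with $0\leq g\leq1$, such that
\[
|D(g+f)|\geq|Dg|=1\quad\text{a.e.},\qquad\text{for every Lipschitz }f:X\to\R .
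\]
In particular, $g$ is a $p$-minimizer on $X$ for Lipschitz perturbations but is not a $p$-superminimizer, and Lipschitz functions are not dense in $W^{1,p}(X)$.
\end{theorem}
\begin{proof}
Identify $\mathbb T=\R/\mathbb Z$ with $[0,1)$, and let $\nu:=c\,t^p(1-t)^p\,\d t$ be normalized to have mass one. Define
\[
X:=\mathbb T^\N,\qquad\sfd(x,y):=\sum_{i\geq1}2^{-i}\sfd_{\mathbb T}(x_i,y_i),\qquad\mm:=\nu^{\otimes\N},\qquad g(x):=\sum_{i\geq1}2^{-i}x_i .
\]

\noindent\textbf{Upper bound.} Let $\theta_n:\mathbb T\to[0,1]$ be the continuous function which equals $t$ on $[0,1-n^{-2}]$ and is affine on the remaining arc $J_n$, taken closed. The functions $g_n(x):=\sum_{i\leq n}2^{-i}\theta_n(x_i)$ are $n^2$-Lipschitz and converge boundedly to $g$. Their local Lipschitz constant is at most $1$ outside the closed set
\[
Z_n:=\{x: x_i\in J_n\text{ for some }i\leq n\},
\]
and $\mm(Z_n)\leq cn\cdot n^{-2(p+1)}$. Hence $|Dg_n|\leq1+n^2\one_{Z_n}$, and the right hand side tends to $1$ in $L^p$. So $g$ has a representative in $W^{1,p}(X)$, and $|Dg|\leq1$.

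\noindent\textbf{Lower bound.} Let $f$ be $L$-Lipschitz and fix $i$. Consider the segments obtained by letting $x_i$ vary in a compact subinterval of $(0,1)$, with the other coordinates frozen. The density of $\nu$ is bounded below on that subinterval. By Fubini's theorem, a function in $L^p(\mm)$ is therefore integrable along almost every such segment. Consequently the upper gradient inequality holds along almost every such segment and all its subsegments. The segments have speed $2^{-i}$, so
\[
|D(g+f)|\geq2^i|\partial_i(g+f)|=|1+h_i|\quad\text{a.e.},\qquad\text{where }h_i:=2^i\partial_if .
\]

Fix $\eps\in(0,1)$. On each circle in the $i$-th direction we have $|h_i|\leq L$ and $\int_0^1h_i\,\d x_i=0$. Thus $\{h_i\geq-\eps\}$ has length at least $\eps/(L+\eps)$ in that circle. Its $\nu$-measure is then at least some $\delta=\delta(\eps,L,p)>0$.

Let $S:=\{|D(g+f)|\geq1-\eps\}$, and let $E_i$ denote integration in the $i$-th variable with respect to $\nu$. We have shown that $E_i\one_S\geq\delta$ a.e., for every $i$. On the other hand $E_i\phi\to\phi$ in $L^1(\mm)$ for every $\phi\in L^1(\mm)$: the $E_i$ are contractions, and functions of finitely many variables are dense. Hence $\one_S\geq\delta$ a.e., that is, $\mm(S)=1$. Letting $\eps\downarrow0$ gives $|D(g+f)|\geq1$ a.e., and $f=0$ gives $|Dg|=1$.

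Finally, the non-negative perturbation $1-g\in W_c(X)$ reduces the energy of $g$ to zero, and the $W^{1,p}$-distance from $g$ to any Lipschitz function is at least $1$.
\end{proof}

\subsection{Unbounded superharmonic functions}

From now on $X$ is a PI space. A $p$-superharmonic function $u$ belongs to ${\rm T}^p(\Omega)$ and is locally bounded below, but it may have infinite energy. Let $\mathcal C_u$ be the convex cone of non-negative $f\in W_c(\Omega)$ which vanish a.e.\ on $\{u\geq k\}$ for some $k$. The gradient bound in the next lemma is known in essence \cite{KM03}; we include its short proof.

\begin{lemma}\label{le:grad}
Let $u$ be $p$-superharmonic on $\Omega$. Then $u$ has a flux $b$ with $\int b(f)\,\d\mm\geq0$ for all $f\in\mathcal C_u$. Every such flux satisfies
\begin{equation}\label{eq:h}
\int\big(h(u)\,b(f)+f\,h'(u)|Du|^p\big)\,\d\mm\geq0
\end{equation}
for all non-negative $f\in\Test(\Omega)$ and all Lipschitz $h\geq0$ vanishing near $+\infty$.

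Moreover, if $B_{\Lambda r}(x)\subset\Omega$ and $u\geq c$ on this ball, then
\begin{equation}\label{eq:grad}
\fint_{B_{r/2}(x)}|Du|^{p-1}\,\d\mm\leq Cr^{1-p}\Big(\inf_{B_r(x)}u-c\Big)^{p-1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $f\in\mathcal C_u$ vanish a.e.\ on $\{u\geq k\}$. The set $\supp f\cap\{u<k\}$ is admissible, and $P_u(f)=P_{\min\{u,k\}}(f)$ a.e.\ by locality. So $\int P_u(f)\,\d\mm\geq0$, and Theorem \ref{thm:select} gives $b$. Inequality \eqref{eq:h} follows from Proposition \ref{prop:calc}, since $f\,h(u)\in\mathcal C_u$.

For \eqref{eq:grad}, let $v:=u-c+\eps$ with $\eps>0$, and let $\eta$ be a cut-off for $B_r=B_r(x)$. Choosing $f=\eta^p$ and $h(u)=(v^{1-\tau}-k^{1-\tau})^+$ in \eqref{eq:h}, we get
\[
(\tau-1)\int_{\{v<k\}}\eta^pv^{-\tau}|Du|^p\,\d\mm\leq p\int_{\{v<k\}}\eta^{p-1}v^{1-\tau}|Du|^{p-1}|D\eta|\,\d\mm .
\]
We apply H\"older's inequality, absorb the finite left hand side and let $k\to\infty$. This gives
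\[
\fint_{B_{r/2}}v^{-\tau}|Du|^p\,\d\mm\leq Cr^{-p}\fint_{B_r}v^{p-\tau}\,\d\mm .
\]
By H\"older's inequality again, (P3) and \eqref{eq:gamma},
\[
\fint_{B_{r/2}}|Du|^{p-1}\,\d\mm\leq C\Big(r^{-p}\fint_{B_r}v^{p-\tau}\,\d\mm\Big)^{1/q}\Big(\fint_{B_r}v^{\gamma}\,\d\mm\Big)^{1/p}\leq Cr^{1-p}\big(\inf_{B_r}v\big)^{p-1}.
\]
Now let $\eps\downarrow0$.
\end{proof}

\begin{theorem}[PDE characterization of $p$-superharmonic functions]\label{thm:superharm}
Let $X$ be a PI space, and let $u:\Omega\to(-\infty,+\infty]$ be an lsc-regularized function in ${\rm T}^p(\Omega)$.

Then the following are equivalent:
\begin{itemize}
\item[i)] $u$ is $p$-superharmonic.
\item[ii)] $|Du|^{p-1}\in L^1_{loc}(\Omega)$, and there are a flux $b$ of $u$ and a Radon measure $\mu\geq0$ such that
\begin{align}
\int b(f)\,\d\mm&=\int f\,\d\mu,\label{eq:weak}\\
\int\big(\psi(u)\,b(f)+f\,\psi'(u)|Du|^p\big)\,\d\mm&\leq\int f\,\d\mu,\label{eq:entropy}
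\end{align}
for all non-negative $f\in\Test(\Omega)$ and all non-decreasing Lipschitz $\psi:\R\to[0,1]$.
\end{itemize}
If (i) holds, then in (ii) one can take any flux $b$ with $\int b(f)\,\d\mm\geq0$ on $\mathcal C_u$.
\end{theorem}

We call any measure $\mu$ as in (ii) a \emph{Riesz measure} of $u$.

\begin{proof}$\ $\\
\noindent$\mathbf{(i)\Rightarrow(ii)}$. Local integrability follows from \eqref{eq:grad}. Let $b$ be as in Lemma \ref{le:grad}. Apply \eqref{eq:h} with $h=(1-\psi)h_k$, where $h_k(t):=\min\{1,(k-t)^+\}$. Since $h'\leq-\psi'h_k$, we obtain
\[
\int f\,h_k(u)\psi'(u)|Du|^p\,\d\mm\leq\int h_k(u)(1-\psi(u))\,b(f)\,\d\mm .
\]
Letting $k\to\infty$, by monotone and dominated convergence,
\begin{equation}\label{eq:psi}
\int f\,\psi'(u)|Du|^p\,\d\mm\leq\int(1-\psi(u))\,b(f)\,\d\mm .
\end{equation}
The choice $\psi=0$ shows that $f\mapsto\int b(f)\,\d\mm$ is positive on $\Test(\Omega)$. As $X$ is proper, the Riesz theorem gives $\mu$ satisfying \eqref{eq:weak}. Then \eqref{eq:psi} is the same as \eqref{eq:entropy}.

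\noindent$\mathbf{(ii)\Rightarrow(i)}$. Subtracting \eqref{eq:entropy} from \eqref{eq:weak} gives \eqref{eq:psi}. Letting $\psi$ converge pointwise to $\one_{[k,\infty)}$, we find for non-negative $f\in\Test(\Omega)$
\[
0\leq\int_{\{u<k\}}b(f)\,\d\mm\leq\int_{\{u<k\}}P_u(f)\,\d\mm=\int P_{\min\{u,k\}}(f)\,\d\mm .
\]
By \eqref{eq:var} and Lemma \ref{le:approx}, $\min\{u,k\}$ is a $p$-superminimizer. We conclude by (P2).
\end{proof}

\section{Applications}\label{se:appl}

In this section $X$ is a PI space. Once a point $x$ is fixed, we write $B_\rho$ for $B_\rho(x)$.

\subsection{Wolff potential estimates}

The Wolff potential of a measure $\mu$ is
\[
W^\mu(x,r):=\int_0^r\Big(\frac{\rho^p\mu(B_\rho)}{\mm(B_\rho)}\Big)^{\frac1{p-1}}\frac{\d\rho}{\rho}.
\]
The proof below adapts the argument of Kilpel\"ainen and Mal\'y \cite{KiMa}. We give all details, in order to show that \eqref{eq:weak} and \eqref{eq:entropy} suffice.

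\begin{theorem}[Two-sided Wolff estimate]\label{thm:wolff}
Let $u\geq0$ be $p$-superharmonic on $\Omega\supset B_{\Lambda r}(x)$, and let $\mu$ be any Riesz measure of $u$. Then
\[
C^{-1}\,W^\mu(x,r/4)\leq u(x)\leq C\Big(\inf_{B_r(x)}u+W^\mu(x,2r)\Big).
\]
\end{theorem}
\begin{proof}$\ $\\
\noindent\textbf{Lower bound.} Put $M(\rho):=\inf_{B_\rho}u$, so that $0\leq M(\rho)\leq u(x)$ for $\rho\leq\Lambda r$. For $\rho\leq r$, test \eqref{eq:weak} with a cut-off for $B_{\rho/2}$ and apply \eqref{eq:grad} with $c=M(\Lambda\rho)$. We get
\[
\mu(B_{\rho/4})\leq\frac C\rho\int_{B_{\rho/2}}|Du|^{p-1}\,\d\mm\leq C\rho^{-p}\mm(B_\rho)\big(M(\rho)-M(\Lambda\rho)\big)^{p-1}.
\]
Therefore
\[
W^\mu(x,r/4)\leq C\int_0^r\big(M(\rho)-M(\Lambda\rho)\big)\frac{\d\rho}\rho\leq Cu(x)\log\Lambda .
\]

\noindent\textbf{An energy estimate.} Let $\rho\leq r$, $l\geq0$ and $\delta>0$, and let $\eta$ be a cut-off for $B:=B_\rho$. Set
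\[
v:=\frac{(u-l)^+}\delta,\qquad w:=(1+v)^{1-\tau/p}-1 .
\]
Use \eqref{eq:entropy} with $f=\eta^p$ and $\psi(u)=1-(1+v)^{1-\tau}$, and divide by $\delta^{p-1}$. This gives
\[
(\tau-1)\int\eta^p(1+v)^{-\tau}|Dv|^p\,\d\mm\leq\delta^{1-p}\mu(B)+p\int\eta^{p-1}|Dv|^{p-1}|D\eta|\,\d\mm<\infty .
\]
Since $|Dw|^p\leq(1+v)^{-\tau}|Dv|^p$, Young's inequality yields
\[
\fint_B\rho^p\eta^p|Dw|^p\,\d\mm\leq CQ,\qquad Q:=\fint_B\one_{\{v>0\}}(1+v)^\gamma\,\d\mm+\delta^{1-p}\frac{\rho^p\mu(B)}{\mm(B)} .
\]
Also $w^p\leq\one_{\{v>0\}}(1+v)^\gamma$, because $p-\tau<\gamma$. Applying (P1) to $\eta\min\{w,k\}$ and letting $k\to\infty$, we obtain $\fint_B(\eta w)^{\kappa p}\,\d\mm\leq CQ^\kappa$.

By \eqref{eq:gamma} we have $v^\gamma\leq(1+w)^{\kappa p}$. Hence for every $\theta>0$
\[
v^\gamma\leq\theta^\gamma\one_{\{v>0\}}+C_\theta w^{\kappa p}.
\]
Choosing $\theta$ small in terms of the doubling constant, we conclude that
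\begin{equation}\label{eq:step}
\fint_{B_{\rho/2}}v^\gamma\,\d\mm\leq\frac12\fint_B\one_{\{v>0\}}\,\d\mm+C_1Q^\kappa .
\end{equation}

\noindent\textbf{Upper bound.} Since $\kappa>1$, we can fix $\eps\in(0,1)$ with $C_1((2^\gamma+1)\eps)^\kappa<\eps/2$. Let $r_j:=2^{-j}r$ and $l_0:=0$, and define
\[
\delta_j:=\Big(\frac1\eps\fint_{B_{r_j}}\big((u-l_j)^+\big)^\gamma\,\d\mm\Big)^{1/\gamma},\qquad l_{j+1}:=l_j+\delta_j,\qquad\omega_j:=\Big(\frac{r_j^p\mu(B_{r_j})}{\mm(B_{r_j})}\Big)^{\frac1{p-1}} .
\]
By (P3) all the $\delta_j$ are finite, and $\delta_0\leq C\inf_{B_r}u$. We claim that
\begin{equation}\label{eq:rec}
\delta_{j+1}\leq\tfrac12\delta_j+\eps^{-1/(p-1)}\omega_j .
\end{equation}
We may assume $\delta_{j+1}>\delta_j/2$. Then $\delta_j>0$, because $\delta_j=0$ forces $\delta_{j+1}=0$. Apply \eqref{eq:step} with $\rho=r_j$, $l=l_{j+1}$ and $\delta=\delta_{j+1}$, so that its left hand side equals $\eps$. The function $v_j:=(u-l_j)^+/\delta_j$ satisfies $\fint_{B_{r_j}}v_j^\gamma\,\d\mm=\eps$. On $\{v>0\}$ we have $v_j>1$ and $v\leq2(v_j-1)$, hence $1+v\leq2v_j$. Therefore
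\[
\eps\leq\frac\eps2+C_1\Big(2^\gamma\eps+(\omega_j/\delta_{j+1})^{p-1}\Big)^\kappa .
\]
By the choice of $\eps$ this forces $(\omega_j/\delta_{j+1})^{p-1}>\eps$, which proves \eqref{eq:rec}.

Summing \eqref{eq:rec} and using the doubling property,
\[
\sum_j\delta_j\leq2\delta_0+C\sum_j\omega_j\leq C\Big(\inf_{B_r}u+W^\mu(x,2r)\Big).
\]
Finally, $\inf_{B_{r_j}}u\leq l_j+\eps^{1/\gamma}\delta_j\leq l_{j+1}$. Lower semicontinuity then gives $u(x)\leq\sum_j\delta_j$.
\end{proof}

\subsection{The Wiener criterion and the Cartan property}

For $E\subset X$ and $x\in X$ put
\[
a_E(\rho):=\Big(\frac{\rho^p\capp(E\cap B_\rho,B_{2\rho})}{\mm(B_\rho)}\Big)^{\frac1{p-1}} .
\]
The set $E$ is \emph{thin} at $x$ if $\int_0^1a_E(\rho)\frac{\d\rho}\rho<\infty$. This is the usual notion, since $\capp(B_\rho,B_{2\rho})$ is comparable to $\rho^{-p}\mm(B_\rho)$ for small $\rho$ \cite[Chapter 6]{BB}.

Following \cite{KiMa}, we bound the measure of a potential by the capacity. By Remark \ref{re:nonunique}, an arbitrary Riesz measure may charge the region where the function is $p$-harmonic. We therefore build the set $E$ into the selection.

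\begin{proposition}[Upper bound for capacitary potentials]\label{prop:pot}
Let $E\subset X$, $x\in X$ and $r<\frac16\diam X$, and let $u$ be the potential of $E\cap B_r$ in $B_{2r}$. Then
\[
u(x)\leq C\Big(a_E(r)+\int_0^ra_E(\rho)\frac{\d\rho}\rho\Big).
\]
In particular, if $E$ is thin at $x$, then $u(x)<1$ for some arbitrarily small values of $r$.
\end{proposition}
\begin{proof}
Consider the convex cone
\[
\mathcal C:=\{f\in W_c(B_{2r}):f\geq0\text{ q.e.\ on }E\cap B_r\}.
\]
For $f\in\mathcal C$ and $\eps>0$, the function $u+\eps f$ is a competitor in (P4). By \eqref{eq:var} and Theorem \ref{thm:select}, $u$ has a flux $b$ with $\int b(f)\,\d\mm\geq0$ on $\mathcal C$. Since $\mathcal C\supset\mathcal C_u$, Theorem \ref{thm:superharm} associates to $b$ a Riesz measure $\mu$ of $u$.

\noindent\textbf{The measure.} Let $\rho<r$, let $\eta$ be a cut-off for $B_\rho$, and let $\phi$ be a competitor for $\capp(E\cap B_\rho,B_{2\rho})$ with $0\leq\phi\leq1$. Put $J:=\int\phi^{p-1}|Du|^{p-1}|D\phi|\,\d\mm$. Both $\phi^p-\eta$ and $\phi^p(1-u)$ belong to $\mathcal C$. The first inclusion gives
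\[
\mu(B_{\rho/2})\leq\int b(\eta)\,\d\mm\leq\int b(\phi^p)\,\d\mm\leq pJ .
\]
The second gives $\int\phi^p|Du|^p\,\d\mm\leq pJ$. By H\"older's inequality,
\[
J\leq(pJ)^{1/q}\Big(\int|D\phi|^p\,\d\mm\Big)^{1/p},\qquad\text{so that}\qquad J\leq p^{p-1}\int|D\phi|^p\,\d\mm .
\]
Taking the infimum over $\phi$, we get $\mu(B_{\rho/2})\leq p^p\capp(E\cap B_\rho,B_{2\rho})$. Thus
\begin{equation}\label{eq:Wcap}
W^\mu(x,r/2)\leq C\int_0^ra_E(\rho)\frac{\d\rho}\rho .
\end{equation}

\noindent\textbf{The infimum.} Put
\[
t:=\inf_{B_{r/\Lambda}}u\in[0,1],\qquad K:=\int|Du|^p\,\d\mm=\capp(E\cap B_r,B_{2r}),\qquad K_t:=\int_{\{u<t\}}|Du|^p\,\d\mm .
\]
For small $\eps$ of either sign, $u+\eps(\min\{u,t\}-tu)$ is a competitor in (P4). Its energy is
\[
(1+\eps(1-t))^pK_t+(1-\eps t)^p(K-K_t).
\]
The derivative at $\eps=0$ must vanish, so $K_t=tK$. Applying (P1) to $\min\{u,t\}$ on $B_{2r}$, we find $t^p\mm(B_{r/\Lambda})\leq Cr^p\,tK$. Hence $t\leq Ca_E(r)$.

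The estimate now follows from \eqref{eq:Wcap} and Theorem \ref{thm:wolff}, applied with radius $r/\Lambda\leq r/4$. If $E$ is thin at $x$, then $\int_0^ra_E(\rho)\frac{\d\rho}\rho\to0$ and $\liminf_{r\to0}a_E(r)=0$, which proves the last assertion.
\end{proof}

\begin{theorem}[Wiener criterion]\label{thm:wiener}
Let $X$ be a PI space, and let $\Omega\subset X$ be a bounded open set whose complement has positive capacity. A point $x\in\partial\Omega$ is regular if and only if
\[
\int_0^1\Big(\frac{\capp(B_\rho(x)\setminus\Omega,B_{2\rho}(x))}{\rho^{-p}\,\mm(B_\rho(x))}\Big)^{\frac1{p-1}}\frac{\d\rho}\rho=\infty .
\]
\end{theorem}
\begin{proof}
The `if' part is the known one \cite{BMS,JB08}; see also \cite[Chapter 11]{BB}.

For the converse, suppose that $X\setminus\Omega$ is thin at $x$. By Proposition \ref{prop:pot} there are $r>0$ and $\theta<1$ such that the potential $u$ of $B_r\setminus\Omega$ in $B_{2r}$ satisfies $u(x)<\theta$. Let $\Omega':=\Omega\cap B_r$. Perturbations supported in $\Omega'$ do not affect the constraint in (P4). Hence $u$ is $p$-harmonic on $\Omega'$, and $u=H_{\Omega'}u$ there.

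The Lipschitz function $f:=(1-\sfd(\cdot,x)/r)^+$ satisfies $f\leq u$ q.e.\ outside $\Omega'$. Indeed, $u=1$ q.e.\ on $B_r\setminus\Omega$, while $f=0$ outside $B_r$. By (P5), $H_{\Omega'}f\leq u$ on $\Omega'$.

Since $u$ is lsc-regularized, $\{u<\theta\}$ has positive measure in every neighbourhood of $x$. As $u=1$ a.e.\ on $B_r\setminus\Omega$, the set $\{u<\theta\}\cap\Omega'$ accumulates at $x$. Therefore
\[
\liminf_{\Omega'\ni y\to x}H_{\Omega'}f(y)\leq\theta<1=f(x).
\]
So $x$ is irregular for $\Omega'$, and by (P5) it is irregular for $\Omega$.
\end{proof}

Together with \cite{JB06}, this shows that upper gradient and Cheeger $p$-harmonic functions have the same regular boundary points. The next statement was proved in \cite{BBL2} for Cheeger superharmonic functions, and was left open there for upper gradients.

\begin{corollary}[Cartan property]\label{cor:cartan}
Let $E$ be thin at $x\in\overline E\setminus E$. Then there is a bounded $p$-superharmonic function $u$ on a ball centred at $x$ such that $u(x)<\liminf_{E\ni y\to x}u(y)$.
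\end{corollary}
\begin{proof}
By the weak Cartan property \cite{BBL1}, there are two $p$-superharmonic functions near $x$ whose maximum $v$ satisfies $v(x)<\theta<\liminf_{E\ni y\to x}v(y)$ for some $\theta$. The set $G:=\{v>\theta\}$ is open and contains all points of $E$ close to $x$. It is thin at $x$, because $p$-superharmonic functions are finely continuous \cite{JB08,Korte}.

By Proposition \ref{prop:pot}, for a suitable $r$ the potential $u$ of $G\cap B_r$ in $B_{2r}$ satisfies $u(x)<1$. Being lsc-regularized, $u$ equals $1$ at every point of the open set $G\cap B_r$.
\end{proof}

\subsection{The sheaf property on normed spaces}

A space has the sheaf property for $p$-minimizers if a function which is a $p$-minimizer on each member of a family of open sets is also one on their union. The property for $p$-superminimizers is defined in the same way.

\begin{proposition}[Sheaf property and strict convexity]\label{prop:sheaf}
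Equip $\R^n$ with a norm and the Lebesgue measure. The sheaf property for $p$-minimizers holds if and only if the norm is strictly convex. The same is true for $p$-superminimizers.
\end{proposition}
\begin{proof}
If the norm is strictly convex, the space is infinitesimally strictly convex, and \cite[Proposition 5.1]{GM} applies on every relatively compact open subset of the union.

Otherwise, take $v_0,v,\xi,\ell$ as in Remark \ref{re:nonunique} and let $g:=e^\xi$, so that $|Dg|=g$. For $c\in\R$, consider the slab $\Omega_c:=\{|\ell-c|<1/(p-1)\}$ and the vector field
\[
\sigma:=g^{p-1}\big(v_0-(p-1)(\ell-c)\,v\big).
\]
On $\Omega_c$ we have $\|\sigma\|=g^{p-1}$ and $\d g(\sigma)=g^p$, so $f\mapsto\d f(\sigma)$ is a flux of $g$. Moreover
\[
{\rm div}\,\sigma=(p-1)g^{p-1}\big(\xi(v_0)-\ell(v)\big)=0 .
\]
By Theorem \ref{thm:main}, $g$ is a $p$-minimizer on each $\Omega_c$, and these slabs cover $\R^n$. On the other hand, $\inf_{B_r(0)}g\leq1$ while $\fint_{B_r(0)}g^s\to\infty$ as $r\to\infty$. By (P3), $g$ is not even a $p$-superminimizer on $\R^n$.
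\end{proof}

\end{document}
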